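\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\sd}{sd}

\title{Strongly crossing simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Simplices in $\R^d$ are \emph{strongly crossing} if they are pairwise vertex-disjoint and their interiors have a point in common. Dey and Pach conjectured that a family of $d$-simplices on $n$ points in $\R^d$ with no $k$ strongly crossing members has size $O(n^d)$, for all fixed $d$ and $k$. We prove this conjecture with the bound $O_d(kn^d)$, which is tight in both $n$ and $k$. It follows that the second selection lemma holds with every exponent larger than $d+1$, and that $n$ points in $\R^d$ have at most $n^{d-1/d+o(1)}$ halving hyperplanes.
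\end{abstract}

\section{Introduction}

A \emph{geometric $(d+1)$-hypergraph} in $\R^d$ is a pair $H=(V,E)$, where $V$ is a set of points in general position (no $d+1$ on a hyperplane) and $E$ is a family of $(d+1)$-element subsets of $V$, called \emph{edges}. Each edge is identified with the closed simplex that it spans. We say that $k$ edges \emph{strongly cross} if they are pairwise vertex-disjoint and some point is interior to all of them. Let $\ex_d(k,n)$ be the largest number of edges in such a hypergraph with $n$ vertices and no $k$ strongly crossing edges.

Dey and Pach \cite{deypach} proved that $\ex_d(2,n)=\Theta(n^d)$, and conjectured that $\ex_d(k,n)=\Theta(n^d)$ for all fixed $d$ and $k$ (see also \cite{suk3}). The colored Tverberg theorem of \v{Z}ivaljevi\'c and Vre\'cica \cite{zv} gives the bound $O(n^{d+1-\delta})$ for a small $\delta=\delta(d,k)>0$. In the plane, Suk \cite{suk3} proved the conjecture for $k=3$ and for points in convex position, and showed that $\ex_2(k,n)=O(n^{3-1/k})$. To our knowledge, all other cases with $d\geq 2$ have remained open. We prove the conjecture in full.

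\begin{theorem}
\label{main}
For all $d\geq 1$ and $k\geq 2$, we have $\ex_d(k,n)\leq (d+2)^3(k+d)\binom nd$.
\end{theorem}

The edges that meet a fixed set of $k-1$ vertices show that $\ex_d(k,n)\geq (k-1)\binom{n-k+1}{d}$. Hence $\ex_d(k,n)=\Theta_d(kn^d)$ in the whole range $2\leq k\leq n/(d+1)$.

We deduce Theorem \ref{main} from a statement about arbitrary continuous maps. For an abstract $(d+1)$-uniform hypergraph $H$, let $X(H)$ be the simplicial complex whose faces are the nonempty subsets of edges, and let $\partial H$ be the set of its $d$-element faces.

\begin{theorem}
\label{top}
Let $k\geq 2$, and let $H=(V,E)$ be a $(d+1)$-uniform hypergraph with $|E|>(d+1)^2(k-1)|\partial H|$. Then for every continuous map $f:X(H)\to\R^d$, there are $k$ pairwise disjoint edges whose closed simplices have images with a common point.
\end{theorem}

The conjecture was motivated by the problems of point selection and halving hyperplanes. The \emph{second selection lemma} of Alon, B\'ar\'any, F\"uredi, and Kleitman \cite{abfk}, which builds on \cite{bfl,zv}, says that among any $\alpha n^{d+1}$ simplices on $n$ points in $\R^d$, some $\Omega(\alpha^{s_d}n^{d+1})$ have a common point. Their exponent $s_d=(4d+1)^{d+1}$ was reduced to $O(d^5)$ by Rubin \cite{rubin}. Our next result shows that any exponent larger than $d+1$ will do.

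\begin{theorem}
\label{select}
Let $H$ be a geometric $(d+1)$-hypergraph in $\R^d$ with $n$ vertices and $\alpha n^{d+1}>0$ edges. Then some point lies in at least $c_d\,\alpha^{d+1}n^{d+1}/\log^d(2/\alpha)$ edges, where $c_d>0$ depends only on $d$.
\end{theorem}

A \emph{halving hyperplane} of $n$ points in general position in $\R^d$ passes through $d$ of the points and splits the others evenly. The best upper bounds known to us on their number are $O(n^{4-1/18})$ for $d=4$, due to Sharir \cite{sharir}, and $n^{d-\Omega(1/d^5)}$ for $d\geq 5$, due to Rubin \cite{rubin}. Both are improved by the following.

\begin{corollary}
\label{halving}
For every fixed $d\geq 2$, a set of $n$ points in general position in $\R^d$ has $O\left(n^{d-1/d}(\log n)^{1-1/d}\right)$ halving hyperplanes.
\end{corollary}

For $d=2$, Theorem \ref{select} recovers the bound $\Omega(t^3/(n^6\log^2n))$ for $t$ triangles, due to Eppstein \cite{eppstein} and Nivasch and Sharir \cite{ns}. In this case we can remove the logarithmic factor.

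\begin{theorem}
\label{plane}
Among any $t$ triangles spanned by $n$ points in general position in the plane, some $\Omega(t^3/n^6)$ have a common point.
\end{theorem}

Our planar argument borrows from the method of Valtr \cite{valtr} and Suk \cite{suk} for $k$-quasi-planar graphs. They fix a curve, label each edge that crosses it by one of its endpoints, and show that a forbidden crossing pattern keeps many labels from being interleaved. We prove Theorem \ref{plane} with their two sequences of labels. The proof of Theorem \ref{top} also uses labels. We label the points of each simplex by its vertices, so that only a few labels occur above any point of $\R^d$. We analyze such labelings by linear algebra.

The algebraic tools are stresses \cite{lee,tww} and the volume polynomial \cite{mcmullen,timorin}, both from the theory of polytopes. The argument is related to Kalai's bound on intersection patterns of convex sets \cite{kalai}, and to Adiprasito's use of stresses to bound the size of embedded complexes \cite{adiprasito}. We prove everything that we need about these tools.

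\section{Stresses}

Let $H=(V,E)$ be a $(d+1)$-uniform hypergraph with $V=\{1,\ldots,n\}$, and let $X=X(H)$. Fix an integer $N\geq d+1$, and set $p_v=(1,v,\ldots,v^{N-1})\in\R^N$ for $v\in V$. Any $N$ or fewer of these vectors are linearly independent. A \emph{stress} is a family of real numbers $(\omega_\sigma)_{\sigma\in E}$ such that
$$\sum_{v:\ \tau\cup\{v\}\in E}\omega_{\tau\cup\{v\}}\,p_v\ \in\ \mathrm{span}\{p_u:u\in\tau\}\qquad\mbox{for every }\tau\in\partial H.$$
Each $\tau$ imposes $N-d$ homogeneous linear equations, which gives the following.

\begin{lemma}
\label{exists}
If $|E|>(N-d)|\partial H|$, then $H$ has a nonzero stress.
\end{lemma}

We use oriented simplicial chains with coefficients in the exterior power $\Lambda=\bigwedge^{d+1}\R^N$. This space has the inner product
$$\langle a_0\wedge\cdots\wedge a_d,\ b_0\wedge\cdots\wedge b_d\rangle=\det\left(\langle a_i,b_j\rangle\right)_{i,j}.$$
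For an oriented edge $\sigma=[v_0,\ldots,v_d]$, write $p_\sigma=p_{v_0}\wedge\cdots\wedge p_{v_d}$. For a subdivision $Z$ of $X$ and an oriented face $\tau$ of $X$, let $\tau_Z$ be the sum of the simplices of $Z$ that lie in $\tau$ and have the same dimension as $\tau$, each oriented like $\tau$. Given a stress $\omega$, define
$$c_Z=\sum_{\sigma\in E}\omega_\sigma\,\sigma_Z\otimes p_\sigma .$$
This chain does not depend on how the edges are oriented. The coefficient of $\tau=[u_1,\ldots,u_d]$ in $\partial c_X$ is
$$\Big(\sum_v\omega_{\tau\cup\{v\}}\,p_v\Big)\wedge p_{u_1}\wedge\cdots\wedge p_{u_d}=0.$$
Since subdivision commutes with $\partial$, every $c_Z$ is a cycle.

Let $c$ be a $d$-chain in any simplicial complex, and let $m$ map the vertices of that complex to $\R^N$. We define a real number $I(c,m)$, linear in $c$, by
$$I\left([\xi_0,\ldots,\xi_d]\otimes a,\ m\right)=\langle m(\xi_0)\wedge\cdots\wedge m(\xi_d),\ a\rangle .$$
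A wedge product with a repeated factor is zero. Hence, if $h$ is a simplicial map and $m$ is defined on the vertices of its target, then
\begin{equation}
\label{natural}
I(c,m\circ h)=I(h_*c,m).
\end{equation}

\begin{lemma}
\label{invariant}
Let $Z$ be a subdivision of $X$, and let $m,m'$ map the vertices of $Z$ to $\R^N$. Suppose that for every $\sigma\in E$ and every $d$-simplex $\Delta$ of $Z$ lying in $\sigma$, there is a vertex $v\in\sigma$ such that the $2d+2$ numbers $\langle m(\xi),p_v\rangle$ and $\langle m'(\xi),p_v\rangle$, where $\xi\in\Delta$, are all equal. Then $I(c_Z,m)=I(c_Z,m')$.
\end{lemma}

\noindent\textbf{Proof.} We can pass from $m$ to $m'$ by changing one value at a time, and any two consecutive maps satisfy the hypothesis. So assume that $m$ and $m'$ differ only at the vertex $\xi_0$, and put $w=m'(\xi_0)-m(\xi_0)$. Define a linear functional $\psi$ on $(d-1)$-chains by
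$$\psi\left([\eta_1,\ldots,\eta_d]\otimes a\right)=\langle w\wedge m(\eta_1)\wedge\cdots\wedge m(\eta_d),\ a\rangle$$
if $\xi_0\in\{\eta_1,\ldots,\eta_d\}$, and let $\psi$ vanish on all other simplices.

Let $e=\Delta\otimes p_\sigma$, where $\Delta$ is a $d$-simplex of $Z$ in $\sigma$. We claim that
\begin{equation}
\label{local}
I(e,m')-I(e,m)+\psi(\partial e)=0.
\end{equation}
This is clear if $\xi_0\notin\Delta$. Otherwise, up to sign, $\Delta=[\xi_0,\ldots,\xi_d]$. With $m_i=m(\xi_i)$, the left side of (\ref{local}) is
$$\sum_{i=0}^d(-1)^i\langle w\wedge m_0\wedge\cdots\wedge\widehat{m_i}\wedge\cdots\wedge m_d,\ p_\sigma\rangle=\langle w\wedge(m_1-m_0)\wedge\cdots\wedge(m_d-m_0),\ p_\sigma\rangle,$$
where the hat marks an omitted factor. By hypothesis, the vectors $w,m_1-m_0,\ldots,m_d-m_0$ are all orthogonal to $p_v$ for some $v\in\sigma$. So the last determinant has a zero column, which proves (\ref{local}).

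The chain $c_Z$ is a linear combination of such terms $e$, and $\partial c_Z=0$. The lemma follows. $\hfill\square$

\section{Continuous maps}

This section contains the proof of Theorem \ref{top}. We write $\sd Y$ for the barycentric subdivision of a complex $Y$. Its vertices are the simplices of $Y$, and its simplices are the sets of these that are totally ordered by inclusion. The \emph{carrier} of a point of $X$ is the smallest face of $X$ that contains it.

\medskip

\noindent\textbf{Proof of Theorem \ref{top}.} Set $N=(d+1)^2(k-1)$. If a member of $\partial H$ lies in at most $N$ edges, then deleting these edges preserves the inequality $|E|>N|\partial H|$. We may therefore assume that every member of $\partial H$ lies in more than $N$ edges. Let $X=X(H)$, and fix a nonzero stress $\omega$ by Lemma \ref{exists}.

It is enough to find $k$ pairwise disjoint faces of $X$, of any dimensions, whose images have a common point. Indeed, such faces can be enlarged to disjoint edges one at a time. To enlarge $\tau$, let $U$ be the union of the other $k-1$ faces, and take an edge $\sigma\supseteq\tau$ with $|\sigma\cap U|$ minimum. Suppose that $v\in\sigma\cap U$. Since $\sigma\setminus\{v\}$ lies in more than $N\geq|U|$ edges, we can replace $v$ by a vertex outside $U$, contradicting minimality. Hence $\sigma\cap U=\emptyset$.

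Suppose that there are no such faces. By compactness, there is an $\eta>0$ such that no point of $\R^d$ is within distance $\eta$ of the images of $k$ pairwise disjoint faces. Take a $d$-simplex containing $f(X)$, and let $Y$ be a triangulation of it with mesh less than $\eta$. The simplicial approximation theorem gives a subdivision $X'$ of $X$ and a simplicial map $g:X'\to Y$ with $|g(\xi)-f(\xi)|<\eta$ for every vertex $\xi$ of $X'$.

We now label the vertices of $X'$. For a vertex $q$ of $Y$, consider the carriers of all vertices $\xi$ of $X'$ with $g(\xi)=q$. Choose a maximal pairwise disjoint family of these carriers, and let $S(q)\subseteq V$ be its union. By the choice of $\eta$, we have $|S(q)|\leq(d+1)(k-1)$. By maximality, every vertex $\xi$ of $X'$ can be given a label
$$\lambda(\xi)\in S(g(\xi))$$
that is a vertex of the carrier of $\xi$. For a simplex $\delta$ of $X'$, put
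$$A(\delta)=\{\lambda(\xi):\xi\in\delta\}\qquad\mbox{and}\qquad B(\delta)=\bigcup_{q\in g(\delta)}S(q).$$
Then $A(\delta)\subseteq B(\delta)$ and $|B(\delta)|\leq N$. Moreover, if $\delta$ lies in a face $\tau$ of $X$, then $A(\delta)\subseteq\tau$.

Let $y_1,\ldots,y_n$ be real parameters. For $U\subseteq V$ with $|U|\leq N$, let $\mu(U)$ be the unique vector in $\mathrm{span}\{p_v:v\in U\}$ such that
$$\langle\mu(U),p_v\rangle=y_v\qquad\mbox{for all }v\in U.$$
It is a linear function of the parameters $y_v$ with $v\in U$. Let $Z=\sd X'$, and define two maps on the vertices of $Z$ by
$$m_A(\delta)=\mu(A(\delta))\qquad\mbox{and}\qquad m_B(\delta)=\mu(B(\delta)).$$
The next two lemmas evaluate $I$ on these maps.

\begin{lemma}
\label{zero}
For all values of the parameters, $I(c_Z,m_B)=0$.
\end{lemma}

\noindent\textbf{Proof.} The rule $\delta\mapsto g(\delta)$ is a simplicial map $h:Z\to\sd Y$, and $m_B$ factors through $h$. The chain $h_*c_Z$ is a $d$-cycle in a triangulated $d$-simplex, so it is zero. Now apply (\ref{natural}). $\hfill\square$

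\begin{lemma}
\label{coefficient}
$I(c_Z,m_A)$ is a polynomial in $y_1,\ldots,y_n$. For each $\sigma\in E$, the coefficient of $\prod_{v\in\sigma}y_v$ in this polynomial is $(d+1)!\,\omega_\sigma$.
\end{lemma}

\noindent\textbf{Proof.} The rule $\delta\mapsto A(\delta)$ preserves inclusions, so it is a simplicial map $A:Z\to\sd X$. It sends each face of $X$ into itself. As in Sperner's lemma, this implies that $A_*\tau_Z=\tau_{\sd X}$ for every oriented face $\tau$. Indeed, this is clear for vertices. For a face $\tau$ of positive dimension, induction shows that the two chains have the same boundary. Their difference is then a top-dimensional cycle in a triangulation of $\tau$, and so it vanishes.

Thus $A_*c_Z=c_{\sd X}$. The $d$-simplices of $\sd X$ in an edge $\sigma$ correspond to the orderings $(v_0,\ldots,v_d)$ of $\sigma$. With $U_i=\{v_0,\ldots,v_i\}$, the simplex $[U_0,\ldots,U_d]$ is oriented like $[v_0,\ldots,v_d]$. By (\ref{natural}),
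$$I(c_Z,m_A)=\sum_{\sigma\in E}\omega_\sigma\sum_{(v_0,\ldots,v_d)}\det\left(\langle\mu(U_i),p_{v_j}\rangle\right)_{i,j}.$$
The entry in row $i$ and column $j$ equals $y_{v_j}$ whenever $j\leq i$. Subtracting row $i-1$ from row $i$, for $i=d,\ldots,1$, makes the matrix upper triangular. Hence the determinant is
$$y_{v_0}\prod_{i=1}^d\left(y_{v_i}-\langle\mu(U_{i-1}),p_{v_i}\rangle\right).$$
The term subtracted in the $i$th factor is a linear form in $y_{v_0},\ldots,y_{v_{i-1}}$. So the product involves only the parameters indexed by $\sigma$, and its coefficient of $y_{v_0}\cdots y_{v_d}$ is $1$. Summing over the $(d+1)!$ orderings proves the lemma. $\hfill\square$

\medskip

It remains to compare the two maps. Let $\delta_0\subset\cdots\subset\delta_d$ be a $d$-simplex of $Z$ lying in an edge $\sigma$. Then $\delta_0$ is a single vertex $\xi$ of $X'$. Its label $v=\lambda(\xi)$ belongs to $\sigma$, and $v\in A(\delta_i)\subseteq B(\delta_i)$ for all $i$. Therefore
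$$\langle m_A(\delta_i),p_v\rangle=\langle m_B(\delta_i),p_v\rangle=y_v\qquad\mbox{for }i=0,\ldots,d.$$
By Lemmas \ref{invariant} and \ref{zero}, we have $I(c_Z,m_A)=I(c_Z,m_B)=0$ for all values of the parameters. Lemma \ref{coefficient} now gives $\omega=0$, a contradiction. $\hfill\square$

\section{Geometric hypergraphs}

Here we derive Theorems \ref{main} and \ref{select} and Corollary \ref{halving}. Theorem \ref{top} gives a common point of closed simplices, whereas Theorem \ref{main} asks for an interior point. We obtain one by a perturbation.

\medskip

\noindent\textbf{Proof of Theorem \ref{main}.} Let $H$ have vertices $x_1,\ldots,x_n$ and more than $(d+2)^3(k+d)\binom nd$ edges. We regard edges as sets of indices. Put
$$K=(d+1)^2+(d+2)(k-1)+1,$$
so that $K-1\leq(d+2)(k+d)$. Fix a vector $u$ that is not parallel to any facet of any edge. For $\varepsilon>0$, move each $x_v$ to $x_v+\varepsilon^vu$. By Theorem \ref{top}, there are pairwise disjoint edges $\sigma_1,\ldots,\sigma_K$ whose moved simplices have a common point $z=z(\varepsilon)$. Let $\varepsilon\to0$ along a sequence for which these edges do not change.

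For each $i$, write $z=\sum_{v\in\sigma_i}a_v(x_v+\varepsilon^vu)$ as a convex combination, and put
$$t_i=\sum_{v\in\sigma_i}a_v\varepsilon^v>0.$$
Then $z-t_iu=\sum_{v\in\sigma_i}a_vx_v$. For $v\in\sigma_i$, let $\ell_v:\R^d\to\R$ be the barycentric coordinate of $x_v$ in the original simplex $\sigma_i$. By the choice of $u$, there is a constant $\gamma_v\neq0$ such that $\ell_v(z-tu)=\ell_v(z)-\gamma_vt$ for all $t$. Thus
\begin{equation}
\label{bary}
\ell_v(z)-\gamma_vt_i=a_v\geq0\qquad\mbox{for }v\in\sigma_i.
\end{equation}

Pass to a subsequence with the following three properties. Each $\ell_v(z)$ is either always zero or never zero. The largest term in the sum defining $t_i$ has a fixed index $w_i$. Among the numbers $t_i$ and the nonzero numbers $|\ell_v(z)|$, every ratio has a limit in $[0,\infty]$.

Say that two of these numbers have the same \emph{order} if their ratio has a positive finite limit. The orders of the nonzero $|\ell_v(z)|$ are called \emph{special}. Affine functions whose values at $z$ have distinct orders are linearly independent, so there are at most $d+1$ special orders.

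For $w=w_i$, we have $a_w\varepsilon^w\leq t_i\leq(d+1)a_w\varepsilon^w$. Hence $t_i=o(a_w)$, and (\ref{bary}) gives $\ell_w(z)/a_w\to1$. Therefore
$$t_i=\Theta\left(\varepsilon^{w_i}\ell_{w_i}(z)\right).$$
So the orders of $t_i$ and $\ell_{w_i}(z)$ together determine $w_i$. They also determine $i$, since the edges are disjoint. It follows that at most $(d+1)^2$ of the $t_i$ have a special order.

The special orders divide the other orders into at most $d+2$ gaps. By the choice of $K$, some $k$ of the $t_i$, say $t_1,\ldots,t_k$, lie in the same gap. When $\varepsilon$ is small, the sign of each $\ell_v(z)-\gamma_vt_j$ is then nonzero and independent of $j\in\{1,\ldots,k\}$. By (\ref{bary}), this sign is positive for all $v\in\sigma_1\cup\cdots\cup\sigma_k$. Hence $z-t_1u$ is interior to the original simplices $\sigma_1,\ldots,\sigma_k$, and these edges strongly cross. $\hfill\square$

\medskip

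For Theorem \ref{select}, we use random sampling as in the proof of the crossing lemma, followed by the counting argument behind the fractional Helly theorem. The latter rests on this consequence of Helly's theorem.

\begin{lemma}[{\cite[Section 8.1]{matousek}}]
\label{lex}
Suppose that $k\geq d$ compact convex sets in $\R^d$ have a common point. Then the lexicographically smallest point of their intersection is also the lexicographically smallest point of the intersection of some $d$ of them.
\end{lemma}

\noindent\textbf{Proof of Theorem \ref{select}.} Implicit constants in this proof depend only on $d$. Let $t=\alpha n^{d+1}$, and let $D$ be the largest number of edges with a common point. Set
$$r=\lceil\log_2(2/\alpha)\rceil,\qquad k=r+d,\qquad L=(d+1)^2k,\qquad p=\frac{2L}{\alpha n}.$$
Note that $L=O(r)$. We must show that $D=\Omega((\alpha n)^{d+1}/r^d)$, and we distinguish two cases.

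\medskip

\noindent\emph{Case 1.} Suppose that $p>1$, so that $\alpha n=O(r)$. Theorem \ref{top}, with $D+1$ in place of $k$, gives $t\leq(d+1)^2Dn^d$. Hence $D=\Omega(\alpha n)=\Omega((\alpha n)^{d+1}/r^d)$.

\medskip

\noindent\emph{Case 2.} Suppose that $p\leq1$. Let $M$ be the number of families of $k$ pairwise vertex-disjoint edges with a common point. By Lemma \ref{lex}, such a family consists of $d$ edges together with $r$ further edges through a point that the first $d$ determine. Hence
\begin{equation}
\label{upper}
M\leq t^dD^r/r!.
\end{equation}

Keep each vertex independently with probability $p$. The expected number of surviving edges is
$$T=p^{d+1}t=(2L)^{d+1}\alpha^{-d},$$
and the expected number of surviving families is $p^{k(d+1)}M$. Delete one edge from each surviving family. By Theorem \ref{top}, the number of edges left is at most $L$ times the number of surviving $d$-element sets of vertices. Taking expectations, we obtain
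$$T-p^{k(d+1)}M\leq Lp^dn^d=T/2.$$
Together with (\ref{upper}), this gives $T/2\leq T^d(p^{d+1}D)^r/r!$. Since $r!\geq(r/e)^r$,
$$p^{d+1}D\geq\frac re\left(2T^{d-1}\right)^{-1/r}.$$
We have $T^{1/r}=O(1)$, because $1/\alpha\leq2^r$ and $L=O(r)$. Therefore $D=\Omega(r/p^{d+1})=\Omega((\alpha n)^{d+1}/r^d)$. $\hfill\square$

\medskip

\noindent\textbf{Proof of Corollary \ref{halving}.} We follow the reduction of B\'ar\'any, F\"uredi, and Lov\'asz \cite{bfl}. Suppose that there are $t\geq 1$ halving hyperplanes, and consider the $(d-1)$-simplices spanned by the points on them. Project these simplices to $\R^{d-1}$ in a direction parallel to no hyperplane spanned by the points. The result is a geometric $d$-hypergraph in $\R^{d-1}$ with $t$ edges.

By Lov\'asz's lemma, a line in this direction meets the relative interiors of $O(n^{d-1})$ halving simplices \cite[Section 11.3]{matousek}. Also, any point of $\R^{d-1}$ lies on the boundaries of $O(n^{d-1})$ of the $(d-1)$-simplices spanned by $n$ points in general position \cite[Section 9.1]{matousek}. So every point lies in $O(n^{d-1})$ edges. Theorem \ref{select} in dimension $d-1$ now gives
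$$(t/n^{d-1})^d=O\left(n^{d-1}\log^{d-1}n\right),$$
which is the stated bound. $\hfill\square$

\section{The plane}

We finish with the proof of Theorem \ref{plane}, which is independent of the previous sections.

\medskip

\noindent\textbf{Proof of Theorem \ref{plane}.} Rotate the plane so that the points have distinct $x$-coordinates, and write each triangle as $abc$ from left to right. After a reflection, we may assume that $b$ is above $ac$ in $m\geq t/2$ of the triangles. Discard the others, and set $q=\lfloor m/(24n^2)\rfloor$. The theorem is trivial if $q=0$, so let $q\geq1$. We will find a point in at least $q^3/8$ triangles.

For each vertex $b$, let $L_b$ be the vertical line through $b$. Order the triangles $abc$ with middle vertex $b$ by the point where $ac$ crosses $L_b$, from top to bottom, breaking ties arbitrarily. As in \cite{valtr,suk}, let $S_1(b)$ be the resulting sequence of left endpoints $a$, and let $S_2(b)$ be the sequence of right endpoints $c$.

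In each sequence, divide the occurrences of each symbol into \emph{blocks} of $q$ consecutive occurrences. Start at the top, and stop as soon as fewer than $3q$ occurrences remain. The \emph{span} of a block is the segment of $L_b$ between its first and last crossing points. A block of the symbol $a$ in $S_1(b)$ is \emph{good} if every point of its span lies in at least $q^2$ triangles with left vertex $a$. Otherwise it is \emph{bad}. Blocks in $S_2(b)$ are classified in the same way, using right vertices.

\begin{lemma}
\label{blocks}
Each symbol has at most $4n$ bad blocks in all of the sequences $S_1(b)$ together. The same holds for the sequences $S_2(b)$.
\end{lemma}

\noindent\textbf{Proof.} The two statements are mirror images, so we prove the first. Fix $a$. Parametrize the rays going to the right from $a$ by a real number $y$ that increases as the slope decreases, in such a way that the vertices to the right of $a$ lie on the rays $1,2,\ldots$. We identify these vertices with their parameters.

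Suppose that $a$ occurs $s\geq3q$ times in $S_1(b)$, and let $c_1<\cdots<c_s$ be the corresponding right endpoints. Then $b<c_1$. Put $J_b=[b,c_{s-q+1}]$. Let $N_b(y)$ be the number of intervals $J_{b'}$ containing $y$ for which $b'$ lies on $L_b$ or to its right. Each such $b'$ gives at least $q$ triangles $ab'c$ that contain the point where the ray $y$ meets $L_b$. Hence the span of every bad block of $a$ in $S_1(b)$ meets a ray $y$ with $N_b(y)<q$.

Charge this block to the $q$ pairs $(b,i)$, where $i$ is an integer and $y<i\leq y+q$. Each such $i$ lies in $J_b$, because the block is followed by at least $2q$ more occurrences of $a$. Also $N_b(i)<2q$, because an interval $J_{b'}$ that contains $i$ but not $y$ has $y<b'\leq i$.

For a fixed integer $i$, fewer than $2q$ vertices $b$ satisfy both $i\in J_b$ and $N_b(i)<2q$, since the corresponding values $N_b(i)$ are distinct positive integers. So at most $2qn$ pairs are charged. Each pair $(b,i)$ is charged at most twice, since the rays in $[i-q,i)$ meet the spans of at most two blocks of $a$ in $S_1(b)$. The number of bad blocks is therefore at most $2\cdot2qn/q=4n$. $\hfill\square$

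\medskip

By Lemma \ref{blocks}, at most $3q\binom n2+4qn^2\leq6qn^2$ terms of the sequences $S_1(b)$ lie outside good blocks, and likewise for the sequences $S_2(b)$. So at least $m-12qn^2\geq m/2$ triangles $abc$ belong to a good block in both $S_1(b)$ and $S_2(b)$. The spans of these two blocks intersect, and the two blocks determine the triangle.

Let $w$ be the largest number of good blocks whose spans have a common point. If two segments on a vertical line intersect, then one of them contains the top endpoint of the other. There are at most $2m/q$ blocks in total, and so
$$m/2\leq w\cdot2m/q.$$
Thus some point $z$, on some line $L_b$, lies in the spans of at least $q/4$ good blocks. At least $q/8$ of these come from the same sequence, say $S_1(b)$. Their symbols are distinct, since different blocks of one symbol have disjoint spans. Each of these symbols is the left vertex of at least $q^2$ triangles containing $z$. Hence $z$ lies in at least $q^3/8=\Omega(t^3/n^6)$ triangles. $\hfill\square$

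\end{document}
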